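\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[bookmarksnumbered=true,colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Itheorem}{Theorem}
\renewcommand{\theItheorem}{\Alph{Itheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
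\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\HT}{HT}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{Hodge--Tate filtrations and the Grothendieck conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H30; Secondary 14G22, 14F30, 11S20}
\keywords{anabelian geometry; Grothendieck conjecture; Hodge--Tate filtration; Berkovich curves; valued fields; finite-step solvable quotients}

\begin{abstract}
We prove an anabelian theorem over complete algebraically closed $p$-adic fields.
A homomorphism from the fundamental group of a smooth variety to that of a hyperbolic curve comes from a nonconstant morphism if and only if it is nondegenerate and preserves the Hodge--Tate filtration on the first cohomology of every finite \'etale cover.
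We deduce the Hom-version of the Grothendieck conjecture over every discretely valued field of mixed characteristic, over the cyclotomic and Kummer towers of $p$-adic fields, and over every field of characteristic zero that satisfies the Tate conjecture for homomorphisms of semi-abelian varieties at one prime.
We also prove versions for finite-step solvable quotients.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a field of characteristic zero, $p$ a prime, and $\Sigma$ a set of primes containing $p$.
For a geometrically connected variety $X$ over $K$, let $\Delta_X$ be the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\overline K})$, and let $\Pi_X$ be the resulting extension of $G_K$ by $\Delta_X$.
We say that \emph{the Grothendieck conjecture holds over $K$ at $p$} if the natural map
\begin{equation*}
\Hom_K^{\mathrm{dom}}(X,Y)\longrightarrow\Hom_{G_K}^{\mathrm{open}}(\Pi_X,\Pi_Y)/\Inn(\Delta_Y)
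\end{equation*}
from dominant morphisms to open homomorphisms is bijective for every such $\Sigma$, every smooth variety $X$, and every hyperbolic curve $Y$.
Grothendieck \cite{Gro97} proposed this for finitely generated fields.
After work of Nakamura and of Tamagawa \cite{Tam97}, the following results were obtained:
\begin{enumerate}[(a)]
\item Mochizuki proved the conjecture over sub-$p$-adic fields \cite[Theorem~A]{Moc99}.
\item He proved the version for isomorphisms of hyperbolic curves over subfields of finitely generated extensions of $W(\overline{\mathbb F}_p)[1/p]$ \cite[Theorem~4.12]{Moc03}.
\item Tsujimura treated curves of genus zero over fields with a rank one valuation of mixed characteristic whose value group has no nontrivial $p$-divisible element \cite{Tsu24}.
\end{enumerate}
For an arbitrary discretely valued field of mixed characteristic, the group $G_K$ has the properties expected in anabelian geometry.
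It is slim by Minamide--Tsujimura \cite{MiT22} and ab-faithful by Yamaguchi \cite[Theorem~3.6]{Yam26b}.
These results raise the question of which base fields satisfy the conjecture, and of what the Galois action is needed for.

We show that the Galois action is needed only to determine Hodge--Tate filtrations.
Let $C$ be a complete algebraically closed extension of $\QQ_p$.
For a smooth variety $Z$ over $C$, write $F(Z)$ for the kernel of the Hodge--Tate map
\begin{equation*}
\HT\colon H^1(Z,\ZZ_p(1))\otimes C\longrightarrow H^0(Z,\Omega^1_Z).
\end{equation*}
Now let $X$ and $Y$ be defined over $C$, and let $\varphi\colon\Delta_X\to\Delta_Y$ be a homomorphism.
An open subgroup $V$ of $\Delta_Y$ and its inverse image define covers $Y_V\to Y$ and $X_V\to X$.
We call $\varphi$ \emph{Hodge--Tate} if $\varphi^*F(Y_V)\subseteq F(X_V)$ for every $V$.
We call it \emph{nondegenerate} if, for some $V$, the map $\HT\circ\varphi^*$ is nonzero on the cohomology of the smooth compactification of $Y_V$.

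\begin{Itheorem}[Corollary~\ref{cor:torelli}]
\label{intro:torelli}
Let $X$ be a smooth variety and $Y$ a hyperbolic curve over $C$.
Then $f\mapsto f_*$ is a bijection from the nonconstant morphisms $X\to Y$ to the conjugacy classes of nondegenerate Hodge--Tate homomorphisms $\Delta_X\to\Delta_Y$.

If $X$ is also a hyperbolic curve, then every isomorphism $\varphi\colon\Delta_X\to\Delta_Y$ such that $\varphi^*F(Y_V)=F(X_V)$ for all $V$ comes from a unique isomorphism $X\to Y$.
\end{Itheorem}

Thus a hyperbolic curve over $C$ is determined by a pro-$p$ group together with a subspace of the first cohomology of each open subgroup.
This is a non-abelian counterpart of the full faithfulness in the classification of $p$-divisible groups by Fargues \cite{Far19} and Scholze--Weinstein \cite[Theorem~B]{SW13}.
Nondegeneracy cannot be replaced by surjectivity; see Example~\ref{ex:degenerate}.

\medskip

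Theorem~\ref{intro:torelli} reduces the Grothendieck conjecture over $K$ to a condition on Tate modules, which we call \emph{HT-faithfulness}.
In Sections~\ref{sec:descent} and~\ref{sec:valued}, we verify this condition for the following fields.

\begin{Itheorem}[Theorems~\ref{thm:descent} and~\ref{thm:fields} and Proposition~\ref{prop:tate}]
\label{intro:fields}
Let $K$ be a field of characteristic zero.
The Grothendieck conjecture holds over $K$ at $p$ in each of the following cases:
\begin{enumerate}[(a)]
\item\label{item:valued} $K$ has a valuation $v\colon K^\times\to\mathbb R$ such that $v(p)=1$ and $\ZZ[1/p]\not\subseteq v(K^\times)$.
This includes every discretely valued field of mixed characteristic $(0,p)$, with arbitrary residue field.
\item\label{item:kummer} $K$ is a subfield of $\bigcup_n k(\varpi^{1/p^n})$, where $k$ is a complete discretely valued field of mixed characteristic $(0,p)$ and $(\varpi^{1/p^n})_n$ is a compatible system of roots of a uniformizer.
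\item\label{item:cyclotomic} $K$ is a subfield of $k(\mu_{p^\infty})$, where $k$ is a finite extension of $\QQ_p$.
\item\label{item:tate} For every finite extension $K'/K$, every semi-abelian variety $A$ over $K'$, and every abelian variety $B$ over $K'$, the map $\Hom(A,B)\otimes\QQ_p\to\Hom_{G_{K'}}(V_pA,V_pB)$ is surjective.
\end{enumerate}
\end{Itheorem}

Case~\ref{item:valued} contains the base fields of all three results listed above, as well as all higher local fields of mixed characteristic.
To our knowledge, the statement for homomorphisms is new already over $W(\overline{\mathbb F}_p)[1/p]$.
By Example~\ref{ex:residue-zero}, a complete discretely valued field of characteristic zero satisfies the conjecture at some prime exactly when its residue characteristic is positive.
For proper $X$, case~\ref{item:tate} uses only abelian varieties $A$.
So, for proper varieties in characteristic zero, the Tate conjecture for homomorphisms of abelian varieties implies the Grothendieck conjecture.

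\medskip

The proof uses only two steps of the derived series at a time.
Write $\Pi_X^{(m)}$ for the quotient of $\Pi_X$ by the $m$-th closed derived subgroup of $\Delta_X$.

\begin{Itheorem}[Theorem~\ref{thm:descent}]
\label{intro:solvable}
Let $K$ be as in Theorem~\ref{intro:fields}, let $X$ be a smooth variety and $Y$ a hyperbolic curve over $K$, and let $m\ge2$.
For every open homomorphism $\Pi_X^{(m+2)}\to\Pi_Y^{(m+2)}$ over $G_K$, the induced homomorphism $\Pi_X^{(m)}\to\Pi_Y^{(m)}$ comes, up to geometric conjugation, from a unique dominant morphism $X\to Y$.
\end{Itheorem}

Over sub-$p$-adic fields, results of this form with three extra steps are due to Mochizuki \cite[Theorem~18.1]{Moc99}; see also \cite{Yam26a}.
For isomorphisms over finitely generated fields, with $\Sigma$ the set of all primes, Yamaguchi \cite{Yam26c} recovers the curve from the metabelian quotient except in type $(1,1)$.

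\medskip

The plan of the proof of Theorem~\ref{intro:torelli} is that of Mochizuki \cite{Moc99}; see also Faltings's account \cite{Fal98}.
One restricts $\varphi$ to the Galois group of a large valued field $L$, finds line bundles of degree prime to $p$ on the covers attached to the resulting section, approximates the section by points, and concludes that $\varphi$ preserves the equations of the canonical curve.
The use of such covers goes back to \cite{Tam97}.
Mochizuki takes $L$ discretely valued and constructs the line bundles using the arithmetic of the base field.
The new idea here is to take for $L$ the completed residue field of a Berkovich point of type~$4$ over $C$.
Then $G_L$ is pro-$p$ and $\Br(L)=0$, and the point lies in a disc on every cover.
The line bundles can therefore be produced by the exponential map of a Jacobian.
The possibility of a more conceptual proof of Mochizuki's theorem over $\mathbb C_p$ was suggested by Wang \cite{Wan26}, who had a different method in mind.

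\section{The Hodge--Tate map and Kummer classes}
\label{sec:ht}

Varieties and curves are geometrically connected, homomorphisms of profinite groups are continuous, and commutator subgroups are closed.
For a profinite group $G$, let $G^{[m]}$ be its $m$-th derived subgroup and put $G^m\coloneqq G/G^{[m]}$.
We allow $m=\infty$, with $G^{[\infty]}\coloneqq1$ and $\infty\pm j=\infty$.
The smooth compactification of a smooth curve $Y$ is denoted by $\overline Y$.
In Sections~\ref{sec:ht}--\ref{sec:torelli}, everything is defined over $C$ unless stated otherwise.

For a connected smooth rigid space $Z$, let $\kappa\colon\mathcal O(Z)^\times\to H^1(Z,\ZZ_p(1))=\varprojlim_nH^1_{\text{\'et}}(Z,\mu_{p^n})$ be the Kummer map.
We use the following facts from $p$-adic Hodge theory; see \cite[Theorem~3.20, Proposition~3.23, and Lemma~3.24]{Sch13} and \cite[Theorem~13.3]{BMS18}.
The isomorphism $R^1\nu_*\widehat{\mathcal O}(1)\simeq\Omega^1_Z$, where $\nu$ is the projection from the pro-\'etale site to the \'etale site, defines a $\ZZ_p$-linear map
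\begin{equation*}
\HT\colon H^1(Z,\ZZ_p(1))\longrightarrow H^0(Z,\Omega^1_Z).
\end{equation*}
It commutes with pullback and with continuous automorphisms of $C$, and
\begin{equation}
\label{eq:dlog}
\HT(\kappa(u))=du/u.
\end{equation}
For a smooth variety $Z$, we apply this to $Z^{\an}$ and put
\begin{equation*}
H(Z)\coloneqq H^1(Z,\ZZ_p(1))\otimes_{\ZZ_p}C,\qquad F(Z)\coloneqq\ker(\HT|_{H(Z)}).
\end{equation*}
If $Z$ is proper, then there is a functorial exact sequence
\begin{equation}
\label{eq:ht-sequence}
0\to H^1(Z,\mathcal O_Z)(1)\to H(Z)\xrightarrow{\HT}H^0(Z,\Omega^1_Z)\to0.
\end{equation}

The next lemma shows that~\eqref{eq:dlog} computes $\HT$ locally.
For $\rho\in|C^\times|$, let $\BB_\rho$ be the closed polydisc of radius $\rho$ about the origin, in any fixed dimension.

\begin{lemma}
\label{lem:disc}
Let $c\in H^1(\BB_1,\ZZ_p(1))$ and $\rho<1$.
Then $c|_{\BB_\rho}=\kappa(u)$ for some $u\in\mathcal O(\BB_\rho)$ with $u(0)=1$ and $|u-1|\le\rho$.
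\end{lemma}

\begin{proof}
Since $\Pic(\BB_1)=0$ and $C^\times$ is divisible, we have $H^1(\BB_1,\mu_{p^n})=U/U^{p^n}$, where $U$ is the group of $a\in\mathcal O(\BB_1)$ with $a(0)=1$ and $|a-1|<1$.
Hence $c$ is represented by elements $a_n\in U$ with $a_{n+1}=a_nb_n^{p^n}$ and $b_n\in U$.
On $\BB_\rho$, every $b\in U$ satisfies $|b-1|\le\rho$ and
\begin{equation*}
|b^p-1|\le\max(|p|,\rho^{p-1})\,|b-1|.
\end{equation*}
Therefore the products $e_n\coloneqq\prod_{j\ge n}b_j^{p^{j-n}}$ converge on $\BB_\rho$.
The function $u\coloneqq a_ne_n^{p^n}$ does not depend on $n$ and has the required properties.
\end{proof}

For a smooth variety $Z$, let $\Omega(Z)$ be the space of $1$-forms with logarithmic poles along the boundary of a normal crossings compactification.
Let $Z\to A$ be the Albanese morphism to a semi-abelian variety.
It induces an isomorphism on $H^1(-,\QQ_p)$ and identifies $\Omega(Z)$ with the space of invariant forms on $A$ \cite{Iit76}.
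Write $A_0$ for the quotient of $A$ by its maximal torus.

\begin{lemma}
\label{lem:albanese}
We have $\HT(H(Z))=\Omega(Z)$ and $F(Z)=F(A)=F(A_0)$.
In particular, if $Z$ is a curve and $J$ is the Jacobian of $\overline Z$, then $F(Z)=F(\overline Z)=F(J)$.
\end{lemma}

\begin{proof}
Translations act trivially on $H(A)$, so $\HT(H(A))$ consists of invariant forms.
We may therefore assume that $Z=A$.
Let $S$ be the maximal torus of $A$.
Then $\HT$ maps the exact sequence $0\to H(A_0)\to H(A)\to H(S)\to0$ to the corresponding exact sequence of invariant forms.
It is surjective on the left by~\eqref{eq:ht-sequence} and bijective on the right by~\eqref{eq:dlog}.
The snake lemma gives both assertions.
\end{proof}

For varieties, $\HT$ commutes with passage to a larger complete algebraically closed field.
Indeed, the two forms to be compared are algebraic by Lemma~\ref{lem:albanese}, and they agree on a polydisc by Lemma~\ref{lem:disc} and~\eqref{eq:dlog}.

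\begin{definition}
\label{def:ht}
Let $X$ be a smooth variety, $Y$ a hyperbolic curve, $2\le n\le\infty$, and $\varphi\colon\pi_1(X)\to\Delta_Y^n$ a homomorphism.
For an open subgroup $V$ of $\Delta_Y^n$, let $Y_V$ and $X_V$ be the connected covers defined by $V$ and $\varphi^{-1}(V)$.
If $V\supseteq(\Delta_Y^n)^{[n-1]}$, then every homomorphism $\pi_1(Y_V)\to\ZZ_p(1)$ factors through $V$, and we obtain $\varphi^*\colon H(Y_V)\to H(X_V)$.

We say that $\varphi$ is \emph{Hodge--Tate} if $\varphi^*F(Y_V)\subseteq F(X_V)$ for all such $V$.
In this case $\varphi^*$ induces a linear map
\begin{equation*}
\varphi_V^\sharp\colon\Omega(Y_V)\to\Omega(X_V).
\end{equation*}
We say that $\varphi$ is \emph{nondegenerate} if $\varphi_V^\sharp$ is nonzero on $\Omega(\overline Y_V)$ for some $V\supseteq(\Delta_Y^n)^{[n-2]}$.
\end{definition}

By the functoriality of $\HT$, these conditions are invariant under conjugation.
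For the same reason, the maps $\varphi_V^\sharp$ commute with pullback along $V'\subseteq V$, and they are $\pi_1(X)$-equivariant when $V$ is normal.
If $\varphi$ is Hodge--Tate and $g\colon X'\to X$ is a morphism of smooth varieties, then $\varphi\circ g_*$ is Hodge--Tate.

\section{Hodge--Tate homomorphisms and points of type 4}
\label{sec:type-four}

In this section, we prove that a Hodge--Tate homomorphism preserves the polynomial relations among differential forms (Proposition~\ref{prop:relations}).
A complete valued extension $M$ of $C$ is \emph{immediate} if it has the same residue field and value group as $C$.
A point $z\in Z(M)$ induces a homomorphism $z_*\colon G_M\to\pi_1(Z)$, defined up to conjugation.

\begin{lemma}
\label{lem:immediate}
Let $M$ be an immediate extension of $C$.
\begin{enumerate}[(1)]
\item\label{item:pro-p} Every finite extension of $M$ is immediate over $C$, and $G_M$ is a pro-$p$ group.
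\item\label{item:in-disc} Let $X$ be a smooth curve and $x\in X(M)$.
Then there are an open immersion $\BB_1\to X^{\an}$ of rigid spaces and $\rho<1$ such that $x$ factors through $\BB_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The residue field of $M$ is algebraically closed and its value group is divisible.
Hence neither grows in a finite extension, and $G_M$ equals its wild inertia subgroup.
This proves~\ref{item:pro-p}.

The completed residue field of the Berkovich point underlying $x$ is contained in $M$.
Hence this point has type~$1$ or~$4$ \cite[\S1.4.4]{Ber90}.
Such a point of a smooth curve lies in an open disc; for type~$4$, see \cite[Proposition~3.26]{CKP18}.
Choosing two concentric closed subdiscs that contain it proves~\ref{item:in-disc}.
\end{proof}

We first treat homomorphisms to the fundamental group of an abelian variety.
The following lemma is a weak form of the full faithfulness theorems of Tate \cite{Tat67} and Fargues \cite{Far19}, and it has a direct proof.

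\begin{lemma}
\label{lem:abelian}
Let $X$ be a smooth curve, $J$ an abelian variety, and $\psi\colon\pi_1(X)\to T_pJ$ a homomorphism with $\psi^*F(J)\subseteq F(X)$.
Let $M$ be an immediate extension of $C$ and $x\in X(M)$.
Then there exists $b\in J(M)$ such that $b_*=\psi\circ x_*$ in $\Hom(G_M,T_pJ)$.
\end{lemma}

\begin{proof}
Choose $\BB_\rho\subset\BB_1$ as in Lemma~\ref{lem:immediate}\ref{item:in-disc}.
Let $(c_i)$ be a basis of $H^1(J,\ZZ_p(1))=\Hom(T_pJ,\ZZ_p(1))$, and put $\omega_i\coloneqq\HT(c_i)$.
By Lemma~\ref{lem:disc}, we can write $\psi^*c_i|_{\BB_\rho}=\kappa(u_i)$ with $u_i(0)=1$ and $|u_i-1|\le\rho$.
If $\sum_i\alpha_i\omega_i=0$ with $\alpha_i\in C$, then the hypothesis gives $\sum_i\alpha_i\,du_i/u_i=0$, hence $\sum_i\alpha_i\log u_i=0$.
Thus $\omega_i\mapsto\log u_i$ defines a linear map $\Omega(J)\to\mathcal O(\BB_\rho)$.
We regard it as a morphism $\xi\colon\BB_\rho\to\Lie J$ with $\xi(0)=0$.

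The exponential of $J$ converges on a closed polydisc $D\subset\Lie J$ about the origin.
After shrinking $D$, Lemma~\ref{lem:disc} gives $\exp^*c_i=\kappa(w_i)$ with $w_i(0)=1$.
Choose $j\ge0$ such that $p^j\xi$ maps $\BB_\rho$ into $D$, and put $a\coloneqq\exp\circ(p^j\xi)$.
Then $a^*c_i=\kappa(w_i\circ p^j\xi)$.
By~\eqref{eq:dlog}, the logarithmic derivative of $w_i\circ p^j\xi$ is $a^*\omega_i=p^j\,du_i/u_i$.
Comparing values at the origin gives $w_i\circ p^j\xi=u_i^{p^j}$.
Hence $a^*c_i=p^j\psi^*c_i$ on $\BB_\rho$ for every $i$, and the point $a(x)\in J(M)$ satisfies
\begin{equation*}
a(x)_*=p^j\,\psi\circ x_*.
\end{equation*}
The map $J(M)\to\Hom(G_M,T_pJ)$, $b\mapsto b_*$, is the Kummer homomorphism, and its reduction modulo $p^j$ has kernel $p^jJ(M)$.
Thus $a(x)=p^jb$ for some $b\in J(M)$.
Since $T_pJ$ is torsion-free, we obtain $b_*=\psi\circ x_*$.
\end{proof}

For a smooth proper curve $Z$ of genus at least two, let $P_Z$ be the maximal metabelian pro-$p$ quotient of $\pi_1(Z)$.
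Definition~\ref{def:ht}, with $\Sigma=\{p\}$ and $n=2$, applies to homomorphisms to $P_Z$.

\begin{lemma}
\label{lem:approximation}
Let $X$ be a smooth curve and $\psi\colon\pi_1(X)\to P_Z$ a Hodge--Tate homomorphism.
Let $L$ be an immediate extension of $C$ with $\Br(L)=0$, and let $x\in X(L)$.
Then, for every $n\ge1$, there exists $z\in Z(L)$ such that $z_*$ and $\psi\circ x_*$ induce the same homomorphism $G_L\to P_Z^{\ab}/p^n$.
\end{lemma}

\begin{proof}
Put $s\coloneqq\psi\circ x_*$ and $N\coloneqq\ker(P_Z\to P_Z^{\ab}/p^n)$.
Let $J$ be the Jacobian of the cover $Z_N$, so that $T\coloneqq N^{\ab}$ is $T_pJ$.
We have $\pi_1(Z_L)=\pi_1(Z)\times G_L$.
The pairs $(\gamma,\sigma)$ such that $\gamma$ and $s(\sigma)$ have the same image in $P_Z/N$ form an open subgroup, which defines a geometrically connected cover $W\to Z_L$.
The image in $Z(L)$ of any point of $W(L)$ has the required property.
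It therefore suffices to show that $W(L)\ne\emptyset$.

Let $E\coloneqq\Pic^1_{W/L}$, which is a torsor under $A\coloneqq\Pic^0_{W/L}$.
We first show that this torsor is trivial.
The morphism $W\to E$ identifies the geometrically pro-$p$ fundamental group of $E$ with
\begin{equation*}
\Pi\coloneqq\{(\gamma,\sigma)\in P_Z/[N,N]\times G_L:\gamma N=s(\sigma)N\},
\end{equation*}
which is an extension of $G_L$ by $T$.
It has the section $\tilde s(\sigma)\coloneqq(s(\sigma),\sigma)$.
Let $M$ be the fixed field of $s^{-1}(N)$, and write $[M:L]=p^k$.
The open subgroup $p^kT\cdot\tilde s(G_L)$ of $\Pi$ defines a cover $E'\to E$.

Over $M$, we have $W_M=(Z_N)_M$.
A point of $Z_N(C)$ identifies $E_M$ with $J_M$, and the inverse image of $G_M$ in $\Pi$ is $T\times G_M$.
Since $s(G_M)\subseteq N$, the point $x$ lifts to a point $x'\in X_N(M)$ with $\psi\circ x'_*=s|_{G_M}$.
Apply Lemma~\ref{lem:abelian} to $x'$ and the homomorphism $\pi_1(X_N)\to T$ induced by $\psi$.
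We obtain a point $b\in E(M)$ whose section is $\tilde s|_{G_M}$.
Hence $b$ lifts to $E'$, and $E'(M)\ne\emptyset$.

Geometrically, $E'\to E$ is multiplication by $p^k$ on $J$.
Hence $E'$ is a torsor under its Albanese variety $A'$, and $E'\to E$ is equivariant for an isogeny $A'\to A$ with kernel $A'[p^k]$.
Write this isogeny as $p^k\lambda$, where $\lambda$ is an isomorphism.
Then
\begin{equation*}
[E]=\lambda_*(p^k[E'])\quad\text{in }H^1(L,A).
\end{equation*}
Since $E'$ has a point over an extension of degree $p^k$, restriction and corestriction give $p^k[E']=0$.
Thus $E(L)\ne\emptyset$.

Since $\Br(L)=0$, a point of $E(L)$ is represented by a divisor of degree one on $W$.
By Lemma~\ref{lem:immediate}\ref{item:pro-p}, the degree of every closed point of $W$ is a power of $p$.
Hence some closed point has degree one.
\end{proof}

To pass from congruences of Galois characters to differential forms, we need a bounded derivation.
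Let $\partial$ be a $C$-derivation of a field $L$, let $S$ be a smooth curve, and let $z\in S(L)$.
For a form $\omega$ on $S$, written as $\sum_ia_i\,db_i$ near $z$, put $\langle\omega,z\rangle\coloneqq\sum_ia_i(z)\,\partial(b_i(z))\in L$.
This is the value of $\omega$ on the tangent vector at $z$ defined by $\partial$.

\begin{lemma}
\label{lem:derivation}
Let $X$ be a smooth curve.
After enlarging $C$, there exist an immediate extension $L$ of $C$ with $\Br(L)=0$, a point $x\in X(L)$, a $C$-derivation $\partial$ of $L$, and $r>0$ with the following properties:
\begin{enumerate}[(1)]
\item\label{item:generic} The point $x$ lies over the generic point of $X$, and $\partial$ is nonzero on $C(X)$.
\item\label{item:estimate} Let $S,S'$ be smooth curves, $z\in S(L)$, $z'\in S'(L)$, $c\in H^1(S,\ZZ_p(1))$, and $c'\in H^1(S',\ZZ_p(1))$.
If $z^*c\equiv z'^*c'$ modulo $p^n$ in $\Hom(G_L,\ZZ_p(1))$, then
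\begin{equation*}
|\langle\HT(c),z\rangle-\langle\HT(c'),z'\rangle|\le|p|^n/r.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
We first arrange that $C$ is not spherically complete.
Choose $\lambda_n\in C$ such that $|\lambda_n|$ decreases strictly to a positive limit.
Put $C_0\coloneqq C$, and let $C_n$ be the completed algebraic closure of $C_{n-1}(t_n)$ for the Gauss norm.
In the completion of $\bigcup_nC_n$, let $D_n$ be the closed disc with center $\sum_{i\le n}\lambda_it_i$ and radius $|\lambda_{n+1}|$.
These discs are nested, and $D_n\cap C_{n-1}=\emptyset$.
Their intersection is open and misses the dense subfield $\bigcup_nC_n$, so it is empty.
We replace $C$ by this completion.

Choose a disc in $X^{\an}$ with coordinate $t$.
After rescaling, the $D_n$ define a point of type~$4$ in this disc.
Let $L$ be its completed residue field, $x\in X(L)$ the tautological point, and $r>0$ the limit of the radii.
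Then $L$ is immediate, both $C(t)$ and $C(X)$ are dense in $L$, and $|t-a|\ge r$ for all $a\in C$.
By Krasner's lemma, $G_L$ is a closed subgroup of $G_{C(t)}$.
Hence it has cohomological dimension at most one by Tsen's theorem, and $\Br(L)=0$.

Put $\partial\coloneqq d/dt$.
For $u=\alpha\prod_i(t-a_i)^{n_i}\in C(t)^\times$, we have $\partial u/u=\sum_in_i/(t-a_i)$, hence
\begin{equation*}
|\partial u|\le|u|/r.
\end{equation*}
Thus $\partial$ extends to a continuous derivation of $L$ satisfying the same bound.
Density of $C(X)$ gives~\ref{item:generic}.

The homomorphism $u\mapsto\partial u/u$ maps $L^\times$ to the $p$-adically complete group $\Lambda\coloneqq\{a\in L:|a|\le1/r\}$.
It therefore extends to a homomorphism
\begin{equation*}
\delta\colon\Hom(G_L,\ZZ_p(1))=\varprojlim_nL^\times/L^{\times p^n}\longrightarrow\Lambda.
\end{equation*}
Let $z$ and $c$ be as in~\ref{item:estimate}.
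By Lemmas~\ref{lem:immediate}\ref{item:in-disc} and~\ref{lem:disc}, the point $z$ lies in a closed disc on which $c=\kappa(u)$.
Since $\partial$ is continuous, the chain rule holds for convergent power series.
Hence~\eqref{eq:dlog} gives
\begin{equation*}
\delta(z^*c)=\frac{\partial(u(z))}{u(z)}=\langle\HT(c),z\rangle.
\end{equation*}
The same holds for $z'$ and $c'$, and $\delta(z^*c-z'^*c')\in p^n\Lambda$.
This proves~\ref{item:estimate}.
\end{proof}

\begin{proposition}
\label{prop:relations}
Let $X$ be a smooth curve, $Z$ a smooth proper curve of genus $g\ge2$, and $\psi\colon\pi_1(X)\to P_Z$ a Hodge--Tate homomorphism.
Let $\psi^\sharp\colon\Omega(Z)\to\Omega(X)$ be the induced map, and let $\omega_1,\dots,\omega_g$ be a basis of $\Omega(Z)$.
If $Q$ is a homogeneous polynomial of degree $d$ with $Q(\omega_1,\dots,\omega_g)=0$ in $H^0(Z,(\Omega^1_Z)^{\otimes d})$, then
\begin{equation*}
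Q(\psi^\sharp\omega_1,\dots,\psi^\sharp\omega_g)=0\quad\text{in }H^0(X,(\Omega^1_X)^{\otimes d}).
\end{equation*}
\end{proposition}

\begin{proof}
Enlarging $C$ changes neither the fundamental groups, the hypothesis, nor the conclusion.
Hence we may choose $L$, $x$, $\partial$, and $r$ as in Lemma~\ref{lem:derivation}.
By~\eqref{eq:ht-sequence}, we may assume after a change of basis that $\omega_i=\HT(c_i)$ with $c_i\in H^1(Z,\ZZ_p(1))$.
Lemma~\ref{lem:approximation} gives points $z_n\in Z(L)$ such that $z_n^*c_i\equiv x^*\psi^*c_i$ modulo $p^n$ for all $i$.
By Lemma~\ref{lem:derivation}\ref{item:estimate},
\begin{equation*}
\lim_{n\to\infty}\langle\omega_i,z_n\rangle=\langle\psi^\sharp\omega_i,x\rangle.
\end{equation*}
The polynomial $Q$ vanishes at $(\langle\omega_i,z_n\rangle)_i$ for every $n$, hence at the limit.
By Lemma~\ref{lem:derivation}\ref{item:generic}, this says that $Q(\psi^\sharp\omega_1,\dots,\psi^\sharp\omega_g)$ vanishes on a nonzero tangent vector at the generic point of $X$.
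Thus it is zero.
\end{proof}

\section{Hodge--Tate homomorphisms and morphisms to hyperbolic curves}
\label{sec:torelli}

We apply Proposition~\ref{prop:relations} to the covers of a hyperbolic curve $Y$ and prove Theorem~\ref{intro:torelli}.
A smooth proper curve has gonality at least three exactly when it is non-hyperelliptic of genus at least three.
In that case its canonical map is an embedding, and every curve that dominates it also has gonality at least three.

\begin{lemma}
\label{lem:covers}
Let $Y$ be a hyperbolic curve.
For each of the following conditions, there is an open normal subgroup $V$ of $\Delta_Y^2$ that satisfies it:
\begin{enumerate}[(1)]
\item\label{item:ramified} The ramification index of $\overline Y_V\to\overline Y$ at every cusp exceeds a given integer.
\item\label{item:gonality} The curve $\overline Y_V$ has gonality at least three.
\item\label{item:ratios} The quotient $\Delta_Y^2/V$ is abelian, and the ratios of elements of $\Omega(Y_V)$ generate $C(Y_V)$.
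\end{enumerate}
\end{lemma}

\begin{proof}
We use only subgroups $V$ for which $G\coloneqq\Delta_Y^2/V$ is a $p$-group.
If $Y$ has at least two cusps, then every inertia group has infinite image in the pro-$p$ abelianization.
If $Y$ has one cusp, then the fundamental group is free on generators $a_i,b_i$, and the inertia generator $\prod_i[a_i,b_i]$ has infinite order in a quotient isomorphic to the Heisenberg group over $\ZZ_p$.
This proves~\ref{item:ramified}.

For small $V$, the group $G$ surjects onto $(\ZZ/p^3\ZZ)^2$, and $\overline Y_V$ has genus at least two by~\ref{item:ramified} and the Hurwitz formula.
If $Y$ is proper, we can achieve this with $G$ abelian.
Assume that $\overline Y_V$ is hyperelliptic.
Then the quotient of $G$ by a subgroup of order at most two is a finite $p$-subgroup of $\mathrm{PGL}_2(C)$, hence cyclic or dihedral.
Thus $G$ has a cyclic subgroup of index at most four.
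This is impossible, since cyclic subgroups of $(\ZZ/p^3\ZZ)^2$ have index at least eight.
This proves~\ref{item:gonality}, and also~\ref{item:ratios} for proper $Y$.

Finally, assume that $Y$ is affine.
If its genus is zero, take $Y_V=Y$.
Otherwise take an abelian $p$-cover of degree at least three that is \'etale over $\overline Y$.
In both cases $Y_V$ has at least three cusps, so its log canonical bundle is very ample.
\end{proof}

\begin{lemma}
\label{lem:uniqueness}
Let $X$ be a smooth variety and $f,g\colon X\to Y$ nonconstant morphisms.
If $f$ and $g$ induce conjugate homomorphisms $\pi_1(X)\to\Delta_Y^2$, then $f=g$.
\end{lemma}

\begin{proof}
Choose $V$ as in Lemma~\ref{lem:covers}\ref{item:ratios}.
By hypothesis, $f$ and $g$ have lifts $f_V,g_V\colon X_V\to Y_V$ that induce the same homomorphism $\pi_1(X_V)\to V^{\ab}$.
Hence $f_V^*=g_V^*$ on $H(Y_V)$, and therefore on $\Omega(Y_V)$ by Lemma~\ref{lem:albanese}.
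Pullback of forms by a dominant morphism is injective in characteristic zero.
Taking ratios shows that $f_V$ and $g_V$ agree on $C(Y_V)$.
\end{proof}

\begin{theorem}
\label{thm:geometric}
Let $X$ be a smooth variety, $Y$ a hyperbolic curve, and $2\le m\le\infty$.
Let $\varphi\colon\pi_1(X)\to\Delta_Y^{m+2}$ be a nondegenerate Hodge--Tate homomorphism.
If $m$ is finite, assume that $\varphi$ is open.
Then there is a unique nonconstant morphism $f\colon X\to Y$ such that $f_*$ and $\varphi$ induce conjugate homomorphisms to $\Delta_Y^m$.
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:uniqueness}.
Put $\Delta\coloneqq\Delta_Y^{m+2}$.
Let $\mathcal V$ be the set of open normal subgroups $V\supseteq\Delta^{[m]}$ such that $\overline Y_V$ has gonality at least three and $\varphi_V^\sharp$ is nonzero on $\Omega(\overline Y_V)$.
Both conditions pass to smaller $V$.
Hence $\mathcal V$ is nonempty by nondegeneracy and Lemma~\ref{lem:covers}\ref{item:gonality}, and $\varprojlim_{V\in\mathcal V}\Delta/V=\Delta_Y^m$.

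We first construct a morphism $f_V\colon X_V\to\overline Y_V$ for each $V\in\mathcal V$.
Put $Z\coloneqq\overline Y_V$.
Since $V\supseteq\Delta^{[m]}$, the surjection $\pi_1(Y_V)\to P_Z$ factors through $V$.
Thus $\varphi$ induces a homomorphism $\psi\colon\pi_1(X_V)\to P_Z$.
If an open subgroup of $P_Z$ contains $P_Z^{[1]}$, then its inverse image $V'$ in $V$ contains $\Delta^{[m+1]}$, and the corresponding cover of $Z$ is $\overline Y_{V'}$.
Hence $\psi$ is Hodge--Tate.
For $x\in X_V(C)$, consider the linear map
\begin{equation*}
\theta_x\colon T_xX_V\to\Omega(Z)^\vee,\qquad\theta_x(\xi)(\omega)\coloneqq(\varphi_V^\sharp\omega)(\xi).
\end{equation*}
Every nonzero $\xi$ is tangent to a smooth locally closed curve in $X_V$.
Proposition~\ref{prop:relations}, applied to this curve, shows that $\theta_x(\xi)$ lies in the affine cone over the canonical image of $Z$.
Since this image is not a line, the cone contains no plane.
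Thus $\theta_x$ has rank at most one.
It has rank one on a dense open subset of $X_V$, because $V\in\mathcal V$.
On this subset, $x\mapsto\operatorname{im}\theta_x$ defines a morphism to $Z$.
A rational map from a smooth variety to an abelian variety is a morphism, and $Z$ is closed in its Jacobian.
Hence this morphism extends to $f_V\colon X_V\to\overline Y_V$.

The equivariance of $\varphi_V^\sharp$ gives
\begin{equation}
\label{eq:equivariance}
f_V\circ\gamma=\varphi(\gamma)\circ f_V\quad\text{for every }\gamma\in\pi_1(X).
\end{equation}
Let $V'\subseteq V$ be in $\mathcal V$.
The map $\overline Y_{V'}\to\overline Y_V$ is induced by the linear projection $\Omega(\overline Y_{V'})^\vee\to\Omega(\overline Y_V)^\vee$ at every point where this projection is defined.
If $x'\in X_{V'}(C)$ lies over $x$, then the projection carries $\operatorname{im}\theta_{x'}$ onto $\operatorname{im}\theta_x$.
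Hence $f_{V'}$ lies over $f_V$.

Next, we show that the $f_V$ are nonconstant.
If one is constant, then all are, and their values form a point of $\varprojlim_V\overline Y_V(C)$.
Its stabilizer $I\subseteq\Delta_Y^m$ is procyclic, and it contains the image of $\pi_1(X)$ by~\eqref{eq:equivariance}.
If $m$ is finite, this contradicts openness, since every open subgroup of $\Delta_Y^m$ surjects onto $\ZZ_p^2$.
If $m=\infty$, then $I\cap V$ is an inertia group over a point of $Z=\overline Y_V$, so its image in $P_Z$ is trivial.
Then $\psi$ is trivial, contrary to $V\in\mathcal V$.

By~\eqref{eq:equivariance}, the $f_V$ descend to one nonconstant morphism $f\colon X\to\overline Y$.
Assume that its image contains a cusp $y$, and let $e\ge1$ be the multiplicity of a component of the divisor $f^*y$.
Since $X_V\to X$ is \'etale, the ramification index of $\overline Y_V\to\overline Y$ at $y$ divides $e$ for every $V\in\mathcal V$.
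As $m\ge2$, this contradicts Lemma~\ref{lem:covers}\ref{item:ramified}.
Thus $f$ maps $X$ to $Y$.
The compatible lifts $f_V\colon X_V\to Y_V$ satisfy~\eqref{eq:equivariance}, which means that $f_*$ and $\varphi$ are conjugate in $\Delta_Y^m$.
\end{proof}

\begin{corollary}
\label{cor:torelli}
Theorem~\ref{intro:torelli} holds.
\end{corollary}

\begin{proof}
Let $f$ be nonconstant.
Then $f_*$ is Hodge--Tate by functoriality.
It is nondegenerate because some $\overline Y_V$ has positive genus and pullback of forms by a dominant morphism is injective.
Bijectivity follows from Theorem~\ref{thm:geometric} with $m=\infty$.

If $\varphi$ is an isomorphism with $\varphi^*F(Y_V)=F(X_V)$ for all $V$, then every $\varphi_V^\sharp$ is bijective.
Hence $\varphi$ and $\varphi^{-1}$ are nondegenerate and Hodge--Tate.
The resulting morphisms are mutually inverse by Lemma~\ref{lem:uniqueness}.
\end{proof}

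\begin{example}
\label{ex:degenerate}
Take $\Sigma=\{p\}$, and let $X$ be a proper curve of genus $g$ with good ordinary reduction $X_0$.
The maximal pro-$p$ quotient of $\pi_1(X_0)$ is free of rank $g$.
For large $g$, it surjects onto $\Delta_Y$, and specialization gives a surjection $\varphi\colon\Delta_X\to\Delta_Y$.
Every class $\varphi^*c$ on a cover $X_V$ comes from the special fiber, so it is trivial on each residue disc.
Hence $\HT(\varphi^*c)=0$.
Thus $\varphi$ is surjective and Hodge--Tate, but it does not come from a morphism.
\end{example}

\section{HT-faithfulness and the Grothendieck conjecture}
\label{sec:descent}

We now descend from $C$ to a field $K$ of characteristic zero.
For a semi-abelian variety $A$ over a subfield of $C$, we write $H(A)$ and $F(A)$ for $H(A_C)$ and $F(A_C)$.
Since $H(A)=\Hom_{\QQ_p}(V_pA,C(1))$, a linear map $\lambda\colon V_pA\to V_pB$ induces $\lambda^*\colon H(B)\to H(A)$.

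\begin{definition}
\label{def:faithful}
The field $K$ is \emph{HT-faithful at $p$} if there is an embedding of $\overline K$ into a complete algebraically closed extension $C$ of $\QQ_p$ with the following property.
For every finite extension $K'/K$, every semi-abelian variety $A$ and nonzero abelian variety $B$ over $K'$, and every $G_{K'}$-equivariant linear map $\lambda\colon V_pA\to V_pB$:
\begin{enumerate}[(i)]
\item\label{item:filtration} We have $\lambda^*F(B)\subseteq F(A)$.
\item\label{item:nonzero} If $\lambda$ is surjective, then $\lambda^*H(B)\not\subseteq F(A)$.
\end{enumerate}
\end{definition}

Equivariance is preserved by extension of the base field.
Hence every subfield of an HT-faithful field is HT-faithful.

To treat finite-step solvable quotients, we need the following lemma.
For proper curves and finite $m$, center-freeness is proved in \cite{Yam26a}, where slimness is left open.
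The last paragraph of the proof follows \cite[proof of Theorem~6.4]{Yam26b}.

\begin{lemma}
\label{lem:slim}
Let $Y$ be a hyperbolic curve and $2\le m\le\infty$.
Then $\Delta_Y^m$ is slim, that is, every open subgroup has trivial centralizer.
\end{lemma}

\begin{proof}
For $m=\infty$, see \cite[Proposition~1.4]{MoT08}.
For affine $Y$, the group $\Delta_Y$ is free of rank at least two, and the assertion is proved in \cite[Section~1]{Yam26a}.
Assume that $Y$ is proper and $m$ is finite.
Put $G\coloneqq\Delta_Y^m$, and let $D$ be the abelian subgroup $G^{[m-1]}$.
For open $V\supseteq D$, the group $V^{\ab}$ is the pro-$\Sigma$ first homology of $Y_V$, and $D$ injects into $\varprojlim_VV^{\ab}$.
Let $H$ be an open normal subgroup of $G$, and write $\operatorname{C}_G(H)$ for its centralizer.

We first show that every $z\in D\cap\operatorname{C}_G(H)$ is trivial.
Let $U$ be an open subgroup with $D\subseteq U\subseteq DH$, so that $z$ is central in $U$.
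For $\ell\in\Sigma$, let $\eta\colon U\to\ZZ_\ell$ be the character Poincar\'e dual to the $\ell$-part of the class of $z$ in $U^{\ab}$.
The group $U/D$ surjects onto $\ZZ_\ell^2$.
Let $V$ be the kernel of the resulting map $U\to(\ZZ/\ell^n\ZZ)^2$.
The transfer of $z$ to $V^{\ab}$ is $\ell^{2n}z$, and Poincar\'e duality turns transfer into restriction.
Hence $\eta(V)\subseteq\ell^{2n}\ZZ_\ell$.
Since $u^{\ell^n}\in V$ for every $u\in U$, we obtain $\eta(U)\subseteq\ell^n\ZZ_\ell$.
As $n$ is arbitrary, $\eta=0$.
Thus $z$ vanishes in every $U^{\ab}$, and $z=1$.

The normal subgroups $D$ and $\operatorname{C}_G(H)$ intersect trivially, so they commute.
Hence every $c\in\operatorname{C}_G(H)$ acts trivially on $V^{\ab}$ for each open normal subgroup $V$ of $G$ with $D\subseteq V\subseteq DH$.
The group $G/V$ acts faithfully on the homology of $Y_V$, because $Y_V$ has genus at least two.
Thus $c$ lies in every such $V$, hence in $D$, and $c=1$.
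\end{proof}

\begin{theorem}
\label{thm:descent}
Let $K$ be HT-faithful at $p$, let $X$ be a smooth variety and $Y$ a hyperbolic curve over $K$, and let $2\le m\le\infty$.
Let $\Phi\colon\Pi_X^{(m+2)}\to\Pi_Y^{(m+2)}$ be an open homomorphism over $G_K$.
Then there is a unique dominant $K$-morphism $f\colon X\to Y$ such that $f_*$ and $\Phi$ induce $\Delta_Y^m$-conjugate homomorphisms $\Pi_X^{(m)}\to\Pi_Y^{(m)}$.
In particular, the Grothendieck conjecture holds over $K$ at $p$.
\end{theorem}

\begin{proof}
Choose $\overline K\to C$ as in Definition~\ref{def:faithful}, and identify the geometric fundamental groups over $\overline K$ and over $C$.
The restriction $\varphi\colon\Delta_X^{m+2}\to\Delta_Y^{m+2}$ of $\Phi$ is open.

We first check the hypotheses of Theorem~\ref{thm:geometric}.
Let $V$ be an open subgroup of $\Delta_Y^{m+2}$ that contains the $(m+1)$-st derived subgroup.
Choose an open subgroup $V^+$ of $\Pi_Y^{(m+2)}$ whose geometric part is $V$.
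After shrinking $V^+$, we may assume that $V^+$ and $\Phi^{-1}(V^+)$ have the same image $G_{K'}$ in $G_K$.
These groups define models of $Y_V$ and $X_V$ over $K'$.
Let $A$ be the semi-abelian Albanese variety of $X_V$ and $B$ the Jacobian of $\overline Y_V$.
Then $\varphi$ induces a $G_{K'}$-equivariant map $\lambda\colon V_pA\to V_pB$, which is surjective because $\varphi$ is open.
By Lemma~\ref{lem:albanese}, we have $F(Y_V)=F(B)$ and $F(X_V)=F(A)$.
Hence condition~\ref{item:filtration} shows that $\varphi$ is Hodge--Tate.
Condition~\ref{item:nonzero}, applied to a cover as in Lemma~\ref{lem:covers}\ref{item:gonality}, shows that it is nondegenerate.
Theorem~\ref{thm:geometric} therefore gives a morphism $f\colon X_C\to Y_C$.

Let $\sigma\in\Aut(C/K)$, not necessarily continuous.
Since $\varphi$ commutes with the outer actions of $G_K$, the conjugate of $f$ by $\sigma$ induces the same outer homomorphism to $\Delta_Y^m$ as $f$.
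By Lemma~\ref{lem:uniqueness}, it equals $f$.
The fixed field of $\Aut(C/K)$ is $K$, so $f$ is defined over $K$.

After conjugation, $f_*$ and $\Phi$ agree on $\Delta_X^m$.
For $g\in\Pi_X^{(m)}$, the element $\Phi(g)^{-1}f_*(g)$ then lies in $\Delta_Y^m$ and centralizes the image of $\Delta_X^m$, which is open.
It is trivial by Lemma~\ref{lem:slim}.
Uniqueness follows from Lemma~\ref{lem:uniqueness}.
The last assertion is the case $m=\infty$.
\end{proof}

If $X$ is proper, then the varieties $A$ in this proof are abelian varieties.

\begin{proposition}
\label{prop:tate}
Every field $K$ as in Theorem~\ref{intro:fields}\ref{item:tate} is HT-faithful at $p$.
\end{proposition}

\begin{proof}
Choose any embedding of $\overline K$ into a sufficiently large $C$.
By hypothesis, $\lambda$ is a $\QQ_p$-linear combination of homomorphisms $A\to B$.
Hence~\ref{item:filtration} follows from the functoriality of $\HT$.

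These homomorphisms factor through $A_0$, so by Lemma~\ref{lem:albanese} we may assume in~\ref{item:nonzero} that $A$ is abelian.
Since $\End(A\times B)\otimes\QQ_p$ is semisimple, there exists $\mu\in\Hom(B,A)\otimes\QQ_p$ with $\lambda\mu\lambda=\lambda$.
If $\lambda$ is surjective, then $\lambda\mu=1$.
The inclusion $\lambda^*H(B)\subseteq F(A)$ would give $H(B)=\mu^*\lambda^*H(B)\subseteq F(B)$, contrary to~\eqref{eq:ht-sequence}.
\end{proof}

\section{HT-faithfulness for valued fields of mixed characteristic}
\label{sec:valued}

In this section, we treat the remaining fields of Theorem~\ref{intro:fields}.
Let $k$ be a field of characteristic zero that is complete for a valuation $v\colon k^\times\to\mathbb R$ satisfying
\begin{equation}
\label{eq:value-group}
v(p)=1,\qquad\ZZ[1/p]\not\subseteq v(k^\times).
\end{equation}
This condition passes to finite extensions, since the value group grows by a finite index.
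Let $C$ be the completion of $\overline k$, and let $\chi$ be the $p$-adic cyclotomic character.

For discretely valued fields with perfect residue field, the following lemma is due to Tate \cite{Tat67}.
We follow his method of normalized traces.
The inequality~\eqref{eq:depth} is modeled on Hyodo's estimates for cyclic extensions of degree $p^2$ \cite{Hyo87}.

\begin{lemma}
\label{lem:twists}
We have $C(i)^{G_k}=0$ for every integer $i\ne0$.
\end{lemma}

\begin{proof}
Choose primitive $p^n$-th roots of unity $\zeta_n$ with $\zeta_{n+1}^p=\zeta_n$.
For $n\ge2$, put $k_n\coloneqq k(\zeta_n)$ and $\Gamma_n\coloneqq v(k_n^\times)$, and let $s_n$ be the largest integer with $p^{-s_n}\in\Gamma_n$.
Then $s_{n+1}\le s_n+1$, and the valuation of $\zeta_n-1$ gives $s_n\ge n-1$.
Hence there is $n_0\ge2$ such that $s_{n+1}=s_n+1$ for all $n\ge n_0$.
For these $n$, the extension $k_{n+1}/k_n$ is cyclic of degree $p=(\Gamma_{n+1}:\Gamma_n)$.

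We first describe the ramification of $k_{n+1}/k_n$ for $n\ge n_0$.
If $\pi\in k_{n+1}^\times$ and $v(\pi)\notin\Gamma_n$, then the nonzero terms of a sum $\sum_{j=0}^{p-1}a_j\pi^j$ with $a_j\in k_n$ have distinct valuations modulo $\Gamma_n$.
Expand $\zeta_{n+1}$ in such a basis, let $y_n\in k_n$ be the constant term, and put $\pi_n\coloneqq\zeta_{n+1}-y_n$.
Then $d_n\coloneqq v(\pi_n)$ does not lie in $\Gamma_n$, and hence
\begin{equation*}
d_n=\max_{y\in k_n}v(\zeta_{n+1}-y)>0.
\end{equation*}
Let $\gamma$ be any generator of $\Gal(k_{n+1}/k_n)$, and put
\begin{equation*}
\delta_n\coloneqq v(\gamma\pi_n/\pi_n-1)=\frac1{p-1}-d_n.
\end{equation*}
The unit $\gamma\pi_n/\pi_n$ has norm one and the residue extension is trivial.
Hence its residue is a $p$-th root of unity, which gives $\delta_n>0$.
Expanding in powers of $\pi_n$, we obtain
\begin{equation}
\label{eq:break}
v(\gamma a-a)\ge v(a)+\delta_n\quad\text{for every }a\in k_{n+1}.
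\end{equation}

Next, we show that $\sum_nd_n$ converges.
We use the equality $v((1+w)^p-1)=p\,v(w)$ for $0<v(w)<1/(p-1)$.
It gives $y_{n+1}^p=\zeta_{n+1}(1+z)$ with $z\in k_{n+1}$ and $v(z)=pd_{n+1}$.
Let $\Nm$ be the norm of $k_{n+1}/k_n$.
We have $\Nm(\zeta_{n+1})=(-1)^{p-1}\zeta_n$, and $(-1)^{p-1}$ is a $p$-th power in $k_n$.
Taking norms therefore gives $y\in k_n$ with $(y/\zeta_{n+1})^p=\Nm(1+z)$.
The maximality of $d_n$ implies that $v(\Nm(1+z)-1)\le pd_n$.
On the other hand, $v(\Nm(1+z)-(1+z)^p)\ge v(z)+\delta_n$ by~\eqref{eq:break}.
Since $\delta_n\le1$, it follows that $v(\Nm(1+z)-1)\ge\min(p\,v(z),v(z)+\delta_n)$.
Thus
\begin{equation}
\label{eq:depth}
d_n\ge\min\bigl(pd_{n+1},\,d_{n+1}+\delta_n/p\bigr).
\end{equation}
In particular, $d_n$ decreases and $\delta_n\ge\delta_{n_0}$.
Hence $d_n\ge d_{n+1}+\delta_n/p$ holds for only finitely many $n$, and $d_{n+1}\le d_n/p$ for all other $n$.
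Thus $c\coloneqq(p-1)\sum_{n\ge n_0}d_n$ is finite.

In $\ZZ[\gamma]$, we have $1+\gamma+\dots+\gamma^{p-1}\equiv(\gamma-1)^{p-1}$ modulo $p$.
By~\eqref{eq:break}, the trace of $k_{n+1}/k_n$ raises valuations by at least $(p-1)\delta_n=1-(p-1)d_n$.
Hence
\begin{equation}
\label{eq:trace}
v(\Tr_{k_n/k_{n_0}}a)\ge v(a)+(n-n_0)-c\quad\text{for every }a\in k_n.
\end{equation}

Finally, assume that $b\in C^\times$ satisfies $\sigma b=\chi(\sigma)^{-i}b$ for all $\sigma\in G_k$.
By the Ax--Sen--Tate theorem \cite{Ax70}, the element $b$ lies in the closure of $\bigcup_nk_n$.
Fix $\sigma\in G_{k_{n_0}}$ with $\log\chi(\sigma)\ne0$, and let $R>1$.
If $a\in k_n$ is sufficiently close to $b$, then $\sigma a/a=\chi(\sigma)^{-i}u$ with $u\in k_n$ and $v(u-1)\ge R$.
Taking the norm to $k_{n_0}$ and then the logarithm gives
\begin{equation*}
p^{n-n_0}\,i\log\chi(\sigma)=\Tr_{k_n/k_{n_0}}(\log u).
\end{equation*}
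By~\eqref{eq:trace}, we obtain $v(i\log\chi(\sigma))\ge R-c$.
Since $R$ is arbitrary, this is a contradiction.
\end{proof}

Thus the semilinear representations $C(i)$ are pairwise non-isomorphic, also over every finite extension of $k$.
For a semi-abelian variety $A$ over $k$, Lemma~\ref{lem:albanese} and~\eqref{eq:ht-sequence} show that $F(A)$ is a direct sum of copies of $C(1)$, and that $H(A)/F(A)$ is a direct sum of copies of $C$.
Put
\begin{equation*}
U_A\coloneqq H^1(A_C,\QQ_p(1))\cap F(A).
\end{equation*}
This is a representation of $G_k$.
Since $U_A\otimes C\subseteq F(A)$, the space $U_A\otimes C$ is also a direct sum of copies of $C(1)$.

\begin{lemma}
\label{lem:test}
Let $A$ be a semi-abelian variety and $B$ an abelian variety of dimension $g\ge1$ over $k$.
Let $\lambda\in\Hom_{\QQ_p}(V_pA,V_pB)$.
\begin{enumerate}[(1)]
\item\label{item:test-filtration} Assume that $\lambda$ lies in a $G_k$-subrepresentation that is a successive extension of representations $\QQ_p(i)$ with $i\ge0$.
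Then $\lambda^*F(B)\subseteq F(A)$.
\item\label{item:test-determinant} The representation $\Hom(\bigwedge^{2g}H^1(B_C,\QQ_p(1)),\bigwedge^{2g}U_A)$ has no subquotient isomorphic to $\QQ_p$.
If $\lambda$ is surjective and $\lambda^*H(B)\subseteq F(A)$, then $\bigwedge^{2g}\lambda^*$ is a nonzero element of it.
\end{enumerate}
\end{lemma}

\begin{proof}
The natural map $\Hom(V_pA,V_pB)\to\Hom_C(F(B),H(A)/F(A))$ is equivariant, and its target is a direct sum of copies of $C(-1)$.
By Lemma~\ref{lem:twists}, this target contains no copy of $\QQ_p(i)$ with $i\ge0$.
This proves~\ref{item:test-filtration}.

We have $\bigwedge^{2g}H^1(B_C,\QQ_p(1))\simeq\QQ_p(g)$.
Hence the representation in~\ref{item:test-determinant} becomes a direct sum of copies of $C(g)$ after tensoring with $C$, and $C(g)\not\simeq C$.
Under the hypothesis on $\lambda$, the map $\lambda^*$ embeds $H^1(B_C,\QQ_p(1))$ into $U_A$, which gives the last assertion.
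\end{proof}

For the cyclotomic tower, we recall some facts over a finite extension of $\QQ_p$.
After a further finite extension, the rational Tate module of a semi-abelian variety is semistable \cite{Kis02}.
The Frobenius eigenvalues on its filtered $(\phi,N)$-module are Weil numbers of weights $0$, $-1$, and $-2$, where $\QQ_p(1)$ has weight $-2$.
The monodromy operator $N$ lowers weights by two.
For an abelian variety, it maps the part of weight $0$ isomorphically onto the part of weight $-2$; see \cite{CI99} and \cite{KM74}.

\begin{theorem}
\label{thm:fields}
Every field $K$ as in Theorem~\ref{intro:fields}\ref{item:valued}, \ref{item:kummer}, or~\ref{item:cyclotomic} is HT-faithful at $p$.
\end{theorem}

\begin{proof}
Since HT-faithfulness passes to subfields, we may assume that $K$ is a complete field $k$ satisfying~\eqref{eq:value-group} in case~\ref{item:valued}, and that $K$ is the whole tower over $k$ in the other cases.
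Let $K'$, $A$, $B$, and $\lambda$ be as in Definition~\ref{def:faithful}.
Write $K'=k'K$, where $k'/k$ is finite and $A$ and $B$ are defined over $k'$.
We may replace $k'$ by a finite extension whenever necessary, and we apply Lemma~\ref{lem:test} over $k'$.

\smallskip\noindent\ref{item:valued}
Both $\lambda$ and $\bigwedge^{2g}\lambda^*$ are fixed by $G_{k'}$.
Hence the two parts of Lemma~\ref{lem:test} give conditions~\ref{item:filtration} and~\ref{item:nonzero}.

\smallskip\noindent\ref{item:kummer}
The Kummer class of $\varpi$ has infinite order in $H^1(k,\ZZ_p(1))$, whereas $H^1(\Gal(k(\mu_{p^\infty})/k),\ZZ_p(1))$ is finite.
Hence $\mathcal G\coloneqq\Gal(K'(\mu_{p^\infty})/k')$ is open in $\ZZ_p(1)\rtimes\ZZ_p^\times$, and the image of $G_{K'}$ is open in the factor $\ZZ_p^\times$.
The Lie algebra of $\mathcal G$ has a basis $\tau,\nabla$, tangent to the two factors, with $d\chi(\nabla)=1$ and $[\nabla,\tau]=\tau$.

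Let $w\ne0$ be a $G_{K'}$-invariant vector in a $p$-adic representation of $G_{k'}$.
It generates a representation of $\mathcal G$.
Since $\nabla w=0$, we have $\nabla\tau^iw=i\tau^iw$ for all $i\ge0$.
After enlarging $k'$, the span of the $\tau^iw$ is therefore a successive extension of representations $\QQ_p(i)$ with $i\ge0$, and it has $\QQ_p$ as a quotient.
Taking $w=\lambda$ gives~\ref{item:filtration} by Lemma~\ref{lem:test}\ref{item:test-filtration}.
If~\ref{item:nonzero} failed, then taking $w=\bigwedge^{2g}\lambda^*$ would contradict Lemma~\ref{lem:test}\ref{item:test-determinant}.

\smallskip\noindent\ref{item:cyclotomic}
We may assume that $V_pA$ and $V_pB$ are semistable.
The space $\Hom_{G_{K'}}(V_pA,V_pB)$ is a Hodge--Tate representation of $\Gal(K'/k')$ with Hodge--Tate weights in $\{-1,0,1\}$.
The Lie algebra of this group acts through the Sen operator \cite{Sen80}, hence semisimply with these eigenvalues.
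After enlarging $k'$, we can therefore write
\begin{equation*}
\lambda=\lambda_{-1}+\lambda_0+\lambda_1,
\end{equation*}
where $G_{k'}$ acts on $\lambda_i$ by $\chi^i$.
The image $I_i$ of $\lambda_i$ is a subrepresentation of $V_pB$ and a quotient of $V_pA(i)$.
The Frobenius weights of $V_pA(-1)$ are nonnegative, so $I_{-1}$ is pure of weight $0$ and is killed by $N$.
Since $N$ is injective in weight $0$, we obtain $\lambda_{-1}=0$.
Hence~\ref{item:filtration} follows from Lemma~\ref{lem:test}\ref{item:test-filtration}.

Assume that $\lambda$ is surjective and that $\lambda^*H(B)\subseteq F(A)$.
Since $U_A$ is stable under $G_{k'}$, the map $\lambda_0^*$ also sends $H^1(B_C,\QQ_p(1))$ into $U_A$.
Hence all Hodge--Tate weights of $I_0$ are zero.
By \cite{Sen80}, inertia acts on $I_0$ through a finite quotient, so $N$ kills $I_0$.
Thus $I_0$ has no part of Frobenius weight $0$.
The representation $I_1$ is pure of weight $-2$.
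It follows that $V_pB=I_0+I_1$ has no part of weight $0$, hence none of weight $-2$.
Therefore $\lambda=\lambda_0$ is $G_{k'}$-equivariant, which contradicts case~\ref{item:valued}.
\end{proof}

Theorems~\ref{intro:fields} and~\ref{intro:solvable} follow from Theorem~\ref{thm:descent}, Proposition~\ref{prop:tate}, and Theorem~\ref{thm:fields}.
We close with a standard example.
It shows that the valuation in Theorem~\ref{intro:fields}\ref{item:valued} cannot be allowed to have higher rank, and that ab-faithfulness of $G_K$ does not imply the Grothendieck conjecture.

\begin{example}
\label{ex:residue-zero}
Let $K=k_0((t))$, where $k_0$ has characteristic zero, and put $Y_a\coloneqq\mathbb P^1\setminus\{0,1,\infty,a\}$.
The curves $Y_3$ and $Y_{3+t}$ over $K$ are not isomorphic, since only the first has constant cross-ratios.
Both have good reduction with the same special fiber.
By specialization, both fundamental groups are isomorphic over $G_K$ to $\pi_1(Y_{3,k_0})\times_{G_{k_0}}G_K$.
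Hence the Grothendieck conjecture fails over $K$ at every prime.
For $k_0=\QQ_p$, the field $K$ has a valuation of mixed characteristic with value group $\ZZ^2$, and $G_K$ is ab-faithful by \cite[Theorem~4.2]{Yam26b}.
\end{example}

\end{document}
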